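\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\title{Bott torsion beyond the Abel--Jacobi map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand \A {\mathcal A}
\newcommand \Aff {\mathbb A}
\newcommand \C {\mathbb C}
\newcommand \Gm {\mathbb G_{\mathrm m}}
\renewcommand \P {\mathbb P}
\newcommand \Q {\mathbb Q}
\newcommand \Z {\mathbb Z}
\newcommand \E {\mathcal E}
\newcommand \U {\mathcal U}
\newcommand \V {\mathcal V}
\newcommand \X {\mathcal X}
\newcommand \Fprod {F_{\mathrm{prod}}}
\DeclareMathOperator \Hom {Hom}
\DeclareMathOperator \Spec {Spec}

\newtheorem {thm} {Theorem}
\newtheorem {prop} {Proposition}
\numberwithin {prop} {section}
\newtheorem {cor} [prop] {Corollary}
\newtheorem {lem} [prop] {Lemma}
\newcommand \againlabel {}
\newtheorem* {againthm} {Theorem \againlabel}
\newenvironment {again} [1]
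  {\renewcommand \againlabel {\ref{#1}} \begin{againthm}} {\end{againthm}}
\theoremstyle{definition}
\newtheorem {defn} {Definition}

\begin{document}
\maketitle

\begin{abstract}
We show that for every even $n \ge 28$ there is a smooth complex cubic $n$-fold whose Chow ring and Grothendieck group are infinite modulo every prime, even after dividing out torsion.  These varieties have torsion-free cohomology and no intermediate Jacobians, so the usual explanations for a gap between algebraic and topological K-theory with finite coefficients are unavailable.  More generally, we find infinitely many independent non-divisible cycles arbitrarily deep in the Bloch--Beilinson filtration.  The main tool is an injectivity theorem for exterior products: on a suitable very general variety there are homologically trivial cycles $w$ such that, up to a bounded factor, $w \times z$ is non-zero mod $m$ whenever $z$ survives multiplication by a certain power of the Bott element.
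\end{abstract}

\section*{Introduction}

For a smooth complex projective variety $X$, the comparison maps
\[ \eta_i\colon K_i(X,\Z/m) \to KU^{-i}(X,\Z/m) \]
are isomorphisms for large $i$ by the Lichtenbaum--Quillen conjecture, now a theorem.  In low degrees they can have a kernel, which by Thomason \cite{thomason} consists of the classes killed by a power of the Bott element.  One would like to know where this Bott torsion comes from, and how much of it can be predicted from the cohomology of $X$.

Addington and Elmanto \cite{ae} showed that for many Fano varieties of small dimension there is none.  In particular they computed $K_0$ of the Kuznetsov component $\A_X$ of a cubic hypersurface of dimension 3, 4, or 5 \cite[Thm.~7, \S3.3, \S5]{ae}.  It is the sum of a lattice and a divisible group, the latter being the intermediate Jacobian in dimensions 3 and 5 and a $\Q$-vector space in dimension 4.

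In general, $\eta_0$ has infinite kernel exactly when $K_0(X)/m$ is infinite, which is a question about divisibility of homologically trivial cycles.  Two kinds of non-divisible cycles are known.  The first kind are torsion cycles, such as those of Totaro \cite{totaro_cobordism}, Schreieder \cite{schreieder}, and Alexandrou \cite{alexandrou}, which live on varieties with torsion in their cohomology.  The second kind were discovered by Bloch and Esnault \cite{be}, and are detected by their Abel--Jacobi invariants.  Schoen \cite{schoen_mod_n} used them to show that Chow groups modulo a prime can be infinite, and his result was extended in \cite{rs, totaro_infinite, diaz, scavia}; see \cite{cts} for a recent account.

The first kind vanish in $CH^*(X) \otimes \Q/\Z$, and the second kind need odd cohomology.  So one might hope that the kernel of the Abel--Jacobi map always dies in $CH^*(X) \otimes \Q/\Z$.  This holds for 0-cycles, because algebraically trivial cycles are divisible, and a conjecture of Nori \cite{nori_connectivity} implies it in codimension 2.  It would mean that when $X$ has no odd cohomology, $K_0(X)$ modulo torsion is a lattice plus a $\Q$-vector space, as it is for a cubic 4-fold.  The goal of this paper is to show that this is false, already for cubic hypersurfaces.

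\begin{thm} \label{cubic_thm}
For every even $n \ge 28$ there is a smooth complex cubic $n$-fold $X$ with the following properties.
\begin{enumerate}
\item[(a)] $CH^{n/2+1}(X) \otimes \Q/\Z \cong (\Q/\Z)^{\oplus \infty}$.  In particular $CH^{n/2+1}(X)/\ell$ is infinite for every prime $\ell$.
\item[(b)] The map $\eta_0\colon K_0(\A_X,\Z/m) \to KU^0(\A_X,\Z/m)$ has infinite kernel for every $m > 1$.
\end{enumerate}
\end{thm}
\noindent Here $\oplus\infty$ means a countably infinite direct sum.  The cohomology of $X$ is torsion-free and concentrated in even degrees, so all its intermediate Jacobians vanish and $KU^\text{odd}(X,\Z/m) = 0$.

\subsection*{Divisibility and the Bloch--Beilinson filtration}

The kernel of the Abel--Jacobi map is only the second step in the conjectural Bloch--Beilinson filtration \cite{jannsen}, and one could still hope for divisibility further down.  To discuss this unconditionally we use the following subgroups.

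\begin{defn}
Let $\Fprod^s CH^c(X)$ be the subgroup generated by the cycles $\Gamma_*(z_1 \times \dotsb \times z_s)$, where each $z_i$ is a homologically trivial cycle on a smooth projective variety $Y_i$, and $\Gamma$ is a correspondence from $Y_1 \times \dotsb \times Y_s$ to $X$.
\end{defn}
\noindent These cycles lie in the $s^\text{th}$ step of any filtration that starts with the homologically trivial cycles and is compatible with products and correspondences.

\begin{thm} \label{depth_thm}
For every $s \ge 2$ and all sufficiently large $n$, there is a smooth complex cubic $n$-fold $X$ and an integer $c$ such that the image of
\[ \Fprod^s CH^c(X) \otimes \Q/\Z \to CH^c(X) \otimes \Q/\Z \]
is isomorphic to $(\Q/\Z)^{\oplus \infty}$.
\end{thm}
\noindent Thus no step of the filtration is divisible in general, even up to torsion and finitely generated groups, and even at one prime.  If we do not insist on cubics then the dimension can be smaller.

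\begin{thm} \label{tenfold_thm}
There is a smooth complex projective 10-fold $X$, the product of three elliptic curves and a hypersurface of degree 9 in $\P^8$, such that the kernel of the Abel--Jacobi map on $CH^6(X)$, tensored with $\Q/\Z$, has image $(\Q/\Z)^{\oplus \infty}$ in $CH^6(X) \otimes \Q/\Z$.
\end{thm}

With rational coefficients, cycles beyond the reach of the Abel--Jacobi map are familiar.  Nori \cite{nori_connectivity} found some that are not algebraically trivial, Albano and Collino \cite{ac} and Fakhruddin \cite{fakhruddin} found infinitely many, and Rosenschon and Saito \cite{rosenschon-saito} proved non-vanishing for exterior products.  The usual method is to spread a cycle out over a base $B$ and look at its class in $H^s$ of a local system on $B$.  This says nothing about divisibility: dividing the cycle by $m$ may require a finite cover of $B$, and with finite coefficients every class of positive degree dies on a finite cover of an open set.  Bloch and Esnault got around this for $s = 1$.  As far as we know, it had not been done for any $s \ge 2$.

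\subsection*{Exterior products and the Bott element}

We proceed one factor at a time, and what makes the induction work is to keep track of how many times a cycle can be multiplied by the Bott element before it dies.  Let $\tau \in H^0_\text{mot}(\Spec\C,\Z/m(1)) = \mu_m$ be a generator.  For $z \in CH^c(Y)$ we have classes
\[ \tau^k z \in H^{2c}_\text{mot}(Y,\Z/m(c+k)), \]
which interpolate between the class of $z$ in $CH^c(Y)/m$ for $k = 0$ and its class in $H^{2c}(Y,\Z/m)$ for $k \ge c$.

In \S\ref{degen_sec} we define a \emph{$t$-degeneration} of a smooth projective family $\X \to B$, which gives a local system $P$ of \emph{vanishing classes} in the homology of the fibers.  The basic example is a degeneration of $t$-folds with a vanishing torus $(S^1)^t$.  If $P$ lies in degree $2e-1$, then a family $w$ of homologically trivial cycles of codimension $e$ has a class $\nu(w) \in H^1(B,P_\Q^\vee)$, the image of the cohomology class of its normal function.

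\begin{thm} \label{product_thm}
Let $\X \to B$ be a smooth projective family with a $t$-degeneration in degree $2e-1$.  Let $B_1 \to B$ be \'etale, and let $w_1, \dotsc, w_r \in CH^e(\X_{B_1})$ be homologically trivial on the fibers, with $\nu(w_1), \dotsc, \nu(w_r)$ linearly independent.  Let $X$ be the geometric generic fiber.

Then there is an integer $N > 0$ such that for every smooth complex variety $Y$, all $z_1, \dotsc, z_r \in CH^c(Y)$, every $m > 1$, and every $k$ with $0 \le k < t-e$, we have
\[ \tau^k \sum_i w_i \times z_i = 0 \quad \Longrightarrow \quad N \tau^{e+k} z_i = 0 \text{ for all } i \]
in the motivic cohomology of $X \times Y$ and of $Y$ with $\Z/m$ coefficients.
\end{thm}

When $Y$ is a point and $k=0$, this is a version of Bloch and Esnault's argument, with a complex degeneration in place of $p$-adic Hodge theory.  The new point is that $Y$ is arbitrary and the $z_i$ may be homologically trivial.  To prove it we treat $X$ topologically and $Y$ motivically, using Suslin and Voevodsky's theorem \cite{sv} to integrate a motivic class on $X \times Y$ over a topological cycle in $X$.  This is close in spirit to the correspondence homomorphisms of Friedlander and Mazur \cite{fm}.  Injectivity theorems for exterior products with a very general factor were proved by Schoen \cite{schoen_product}, Schreieder \cite{schreieder}, Alexandrou \cite{alexandrou}, and Alexandrou and Zhou \cite{az}.  There the cycle on the very general factor is torsion or algebraically trivial, so the products vanish after tensoring with $\Q/\Z$.

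We prove Theorem \ref{product_thm} in \S\ref{general_sec}, verify its hypotheses for two kinds of families in \S\ref{elliptic_sec} and \S\ref{hypersurface_sec}, and deduce the other theorems in \S\ref{cubic_sec}.  Our results do not bear on the rationality questions that motivated \cite{ae}.

\subsection*{Conventions}

Varieties are quasi-projective, and are defined over $\C$ unless we say otherwise.  Bases of families are smooth and connected.  Homology and cohomology without further decoration are singular homology and cohomology.  We write $\Lambda = \Z/m$ and $H^{a,q}(Z) = H^a_\text{mot}(Z,\Lambda(q))$, and take $\tau = \exp(2\pi i/m)$.

The geometric generic fiber of a family over $B$ is defined over an algebraic closure of $\C(B)$.  This field is abstractly isomorphic to $\C$, and by choosing an isomorphism we can regard the fiber as a complex variety.  This does not affect Chow groups, motivic cohomology, or homological triviality, and it changes $\tau$ by a unit.

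\section{General results} \label{general_sec}

\subsection{Slant products} \label{slant_sec}

We work in Voevodsky's category of effective geometric motives over $\C$ with $\Lambda$ coefficients \cite{mvw}, so $H^{a,q}(Z) = \Hom(M(Z),\Lambda(q)[a])$ for a smooth variety $Z$.  We need two facts about it.

First, $H^{2q,q}(Z) = CH^q(Z)/m$, and $H^{a,q}(Z) = 0$ for $a > 2q$ \cite[Lec.~19]{mvw}.  By the cancellation theorem \cite[Thm.~16.25]{mvw} and the vanishing of motivic cohomology in negative weights, it follows that for a smooth variety $Y$,
\begin{equation} \label{chow_line}
\Hom(M(Y)(t),\Lambda(q)[2c]) = H^{2c,q-t}(Y) = 0 \qquad \text{if } q < c+t.
\end{equation}

Second, Betti realization is a tensor triangulated functor that takes $M(Z)$ to the singular chains on $Z$ and takes $\tau\colon \Lambda \to \Lambda(1)$ to an isomorphism.  By Suslin and Voevodsky \cite{sv} \cite[Lec.~10]{mvw} it induces an isomorphism
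\begin{equation} \label{suslin_voevodsky}
\Hom(\Lambda[n],M(Z)) \cong H_n(Z,\Lambda).
\end{equation}
The same then holds for every effective geometric motive.  In particular it holds for the cone $M(Z/V)$ of an open immersion $V \subset Z$, which gives the relative homology $H_n(Z,V;\Lambda)$, and for the Tate motives: $\Hom(\Lambda[n],\Lambda(t))$ is $\Lambda \cdot \tau^t$ for $n=0$ and is zero otherwise.

Given $x \in H^{n+2c,q}(Z \times Y)$ and $\gamma \in H_n(Z,\Z)$, we use \eqref{suslin_voevodsky} to define the \emph{slant product} $x/\gamma \in H^{2c,q}(Y)$ as the composition
\[ M(Y)[n] \xrightarrow{\gamma \otimes 1} M(Z) \otimes M(Y) \xrightarrow{\ x\ } \Lambda(q)[n+2c]. \]
It is bilinear, and satisfies $(f^*x)/\gamma = x/f_*\gamma$ for any morphism $f\colon Z' \to Z$.  The same definition pairs a class supported on $(Z \setminus V) \times Y$ with a class $\delta$ in the homology of $(Z,V)$, and for $x$ defined on $V \times Y$ we have $(\partial x)/\delta = \pm\, x/\partial\delta$.

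We say that $\gamma \in H_n(Z,\Z)$ is \emph{divisible by $\tau^t$} if for every $m$, the map $\Lambda[n] \to M(Z)$ factors through $\tau^t\colon \Lambda[n] \to \Lambda(t)[n]$.  For example, the class of $(S^1)^t$ in $\Gm^t$ is divisible by $\tau^t$, because it lies in the summand $\Lambda(t)[t]$ of $M(\Gm^t)$.  From \eqref{chow_line} we get:

\begin{lem} \label{slant_vanishes}
If $\gamma \in H_n(Z,\Z)$ is divisible by $\tau^t$ and $q < c+t$, then $x/\gamma = 0$ for all $x \in H^{n+2c,q}(Z \times Y)$. \qed
\end{lem}

\subsection{Degenerations} \label{degen_sec}

\begin{defn} \label{degen_def}
A \emph{$t$-degeneration in degree $n$} of a smooth projective family $\X \to B$ consists of
\begin{itemize}
\item a smooth connected variety $T$, a smooth connected divisor $D \subset T$, and a dominant morphism $T \setminus D \to B$;
\item a smooth morphism $\U \to T$, not necessarily proper, with an isomorphism $\U_D \cong D \times U_0$ over $D$;
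\item a morphism $\U_{T \setminus D} \to \X$ over $B$; and
\item a class $\gamma_0 \in H_n(U_0,\Z)$ that is divisible by $\tau^t$.
\end{itemize}
\end{defn}

Because $\U \to T$ is a submersion, a compact cycle representing $\gamma_0$ over a point of $D$ can be moved to the nearby fibers, and from there it can be mapped to a fiber of $\X$.  Because $D$ is connected, the resulting class is well-defined up to parallel transport in $B$.  Its parallel transports generate a local subsystem $P$, with stalks $P_b \subset H_n(X_b,\Z)$, whose elements we call \emph{vanishing classes}.

\begin{prop} \label{vanishing_prop}
Suppose that $\X \to B$ has a $t$-degeneration in degree $n$.  Let $B'$ be a connected finite \'etale Galois cover of a dense open set $B^\circ \subset B$, let $Y$ be a smooth variety, and let $x \in H^{n+2c,q}(\X_{B'} \times Y)$ with $q < c+t$.  Then $x/\gamma = 0$ for every vanishing class $\gamma$ in every fiber of $\X_{B'} \to B'$.
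\end{prop}
\begin{proof}
Let $T'$ be the normalization of $T$ in a compositum of $\C(T)$ and $\C(B')$ over $\C(B)$, and let $D' \subset T'$ be a prime divisor over $D$.  After shrinking $T'$ around the generic point of $D'$, we may assume that $T'$ and $D'$ are smooth, that $D'$ is cut out by a function $\epsilon$, and that we have a morphism $T' \setminus D' \to B'$.  Let $T'' \to T'$ be the cover obtained by extracting an $m^\text{th}$ root of $\epsilon$.  Then $T''$ is smooth, and the reduced preimage $D''$ of $D'$ maps isomorphically to $D'$.

Pull $x$ back to $\U_{T' \setminus D'} \times Y$.  The obstruction to extending it across $D'$ is its boundary in the localization sequence for higher Chow groups \cite{bloch_moving}.  This sequence is compatible with flat pullback, and $D'$ pulls back to $mD''$, so passing to $T''$ multiplies the obstruction by $m$ and hence kills it.  Thus the pullback of $x$ extends to a class $\bar x$ on $\U_{T''} \times Y$.

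Place $\gamma_0$ over a point of $D''$ and move it to the fiber over a nearby point of $T'' \setminus D''$; this does not change its class in $H_n(\U_{T''},\Z)$.  Let $b' \in B'$ be the image of that point and let $\gamma_1 \in H_n(X_{b'},\Z)$ be the image of the cycle.  By Lemma \ref{slant_vanishes},
\[ x/\gamma_1 = \bar x/\gamma_0 = 0. \]
The choice of $b'$ and $\gamma_1$ did not depend on $x$, so we also have $(g^*x)/\gamma_1 = 0$ for every $g$ in the Galois group of $B'$ over $B^\circ$.

Now any path in $B$ with endpoints in $B^\circ$ is homotopic to a path in $B^\circ$, which can be lifted to $B'$.  Thus the image in $H_n(\X_{B'},\Z)$ of any vanishing class in any fiber is an integer combination of the classes $g_*\gamma_1$, and the result follows.
\end{proof}

\subsection{The injectivity theorem}

Let $f\colon \X \to B$ have a $t$-degeneration in degree $n = 2e-1$.  If $w \in CH^e(\X_{B_1})$ is homologically trivial on the fibers, then the Leray spectral sequence gives it a class in $H^1(B_1,R^n f_*\Q)$, which we call its \emph{Leray class}.  We write
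\[ \nu(w) \in H^1(B_1,P_\Q^\vee) = \Hom(H_1(B_1,P),\Q) \]
for the image of the Leray class.  Concretely, an element $\theta \in H_1(B_1,P)$ is given by loops $g_j$ based at a point $b$ and classes $\gamma_j \in P_b$ such that $\sum (g_j - 1)\gamma_j = 0$.  If we drag each $\gamma_j$ around $g_j$ and close up the result with a chain in $X_b$, we get a $2e$-cycle in $\X_{B_1}$, and its intersection number with $w$ is the integer $\langle \nu(w),\theta \rangle$.

\begin{again}{product_thm}
Let $w_1, \dotsc, w_r \in CH^e(\X_{B_1})$ be homologically trivial on the fibers, with $\nu(w_1), \dotsc, \nu(w_r)$ linearly independent, and let $X$ be the geometric generic fiber.  Then there is an integer $N > 0$ such that for every smooth complex variety $Y$, all $z_1, \dotsc, z_r \in CH^c(Y)$, every $m > 1$, and every $k$ with $0 \le k < t-e$,
\[ \tau^k \sum_i w_i \times z_i = 0 \quad \Longrightarrow \quad N \tau^{e+k} z_i = 0 \text{ for all } i. \]
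\end{again}

\begin{proof}
By linear independence, the map $H_1(B_1,P) \to \Z^r$ given by the $\nu(w_i)$ has finite cokernel.  Let $N$ be its exponent.  This does not change when we shrink $B_1$, because a dense open set surjects on $H_1(-,P)$.  It is enough to prove that
\begin{equation} \label{goal}
\sum_i \langle \nu(w_i),\theta \rangle\, \tau^{e+k} z_i = 0 \qquad \text{for all } \theta \in H_1(B_1,P).
\end{equation}
Set $q = e+c+k$, and note that $q < c+t$. \medskip

Step 1: We turn the hypothesis into a class on an open set.

Choose cycles representing the $w_i$, let $S \subset \X_{B_1}$ be the union of their supports, and let $\V$ be its complement.  After shrinking $B_1$ we may assume that the pair $(\X_{B_1},\V)$ is topologically locally trivial over $B_1$, and that the fibers of $S$ have pure codimension $e$.  The cycles have classes $[w_i]$ in motivic cohomology with supports in $S$, so we get a class
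\[ u = \tau^k \sum_i [w_i] \times z_i \ \in\ H^{2e+2c,q}_{S \times Y}(\X_{B_1} \times Y). \]
By hypothesis it becomes zero when we forget supports and pass to the geometric generic fiber.  Motivic cohomology commutes with the relevant limit, so this already happens over some connected finite \'etale Galois cover $B'$ of an open set in $B$, which maps to $B_1$.  After shrinking further we may assume that $B' \to B_1$ is finite and Galois too, say with group $G$.  Then over $B'$ we have
\[ u = \partial x \qquad \text{for some } x \in H^{n+2c,q}(\V_{B'} \times Y). \]

Step 2: We use $x$ to construct a monodromy-invariant homomorphism.

Fix $b \in B_1$.  Because $S_b$ has real codimension $2e = n+1$, we have an exact sequence
\[ H_{2e}(X_b,V_b;\Z) \xrightarrow{\partial} H_n(V_b,\Z) \to H_n(X_b,\Z) \to 0. \]
Let $\tilde P_b \subset H_n(V_b,\Z)$ be the preimage of $P_b$.  Each point $b' \in B'$ over $b$ embeds $V_b$ in $\V_{B'}$, and so gives a homomorphism
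\[ \phi_{b'}\colon \tilde P_b \to H^{2c,q}(Y), \qquad \tilde\gamma \mapsto x/\tilde\gamma. \]

We claim that $\phi_{b'}$ does not depend on $b'$.  For $g \in G$ we have $\partial(g^*x - x) = g^*u - u = 0$, so $g^*x - x$ is the restriction of a class $x_g$ on $\X_{B'} \times Y$.  If $\tilde\gamma \in \tilde P_b$ maps to $\gamma \in P_b$, then
\[ \phi_{gb'}(\tilde\gamma) - \phi_{b'}(\tilde\gamma) = x_g/\gamma, \]
and this vanishes by Proposition \ref{vanishing_prop}, which proves the claim.  Write $\phi$ for the common value of the $\phi_{b'}$.  A loop in $B_1$ lifts to a path in $B'$, and transporting a cycle along that path does not change its class in $\V_{B'}$, so $\phi$ is invariant under $\pi_1(B_1,b)$. \medskip

Step 3: We evaluate $\phi$ on boundaries.

Let $\delta \in H_{2e}(X_b,V_b;\Z)$.  The composition
\[ \Lambda[2e] \xrightarrow{\ \delta\ } M(X_b/V_b) \xrightarrow{[w_i]} \Lambda(e)[2e] \]
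is a multiple of $\tau^e$, and taking Betti realizations we see that the multiple is the intersection number $w_i \cdot \delta$.  Thus
\begin{equation} \label{on_boundaries}
\pm\,\phi(\partial\delta) = u/\delta = \sum_i (w_i \cdot \delta)\, \tau^{e+k} z_i.
\end{equation}

Now let $\theta \in H_1(B_1,P)$ be given by loops $g_j$ and classes $\gamma_j \in P_b$, and lift the latter to classes $\tilde\gamma_j \in \tilde P_b$.  Then
\[ \sum_j (g_j - 1)\tilde\gamma_j = \partial\delta \]
for some $\delta$, and $\phi(\partial\delta) = 0$ by Step 2.  To compute $\langle \nu(w_i),\theta \rangle$, we can drag the $\tilde\gamma_j$ around inside $\V$, where they do not meet $w_i$, and close up with $-\delta$.  Hence $\langle \nu(w_i),\theta \rangle = -w_i \cdot \delta$, and \eqref{on_boundaries} gives \eqref{goal}.
\end{proof}

We remark that some bound on $k$ is needed, because $\tau^k w_i = 0$ for $k \ge e$.  For a degenerating family of curves we have $t = e = 1$ and the theorem is empty, as it must be, since Jacobians are divisible.

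\subsection{Independent cycles}

The following notion packages Theorem \ref{product_thm} in a form that can be iterated.

\begin{defn}
Cycles $z_1, \dotsc, z_r \in CH^c(Y)$ are \emph{$k$-independent} if there is an integer $N > 0$ such that for every $m > 1$ and all integers $a_1, \dotsc, a_r$,
\[ \tau^k \sum a_i z_i = 0 \text{ in } H^{2c}_\text{mot}(Y,\Z/m(c+k)) \quad \Longrightarrow \quad m \mid N a_i \text{ for all } i. \]
\end{defn}
\noindent For example, the cycle $1 \in CH^0(\Spec \C)$ is $k$-independent for every $k$.

\begin{cor} \label{induction_step}
In the setting of Theorem \ref{product_thm}, if $0 \le k < t-e$ and $z \in CH^c(Y)$ is $(e+k)$-independent, then the cycles $w_1 \times z, \dotsc, w_r \times z$ on $X \times Y$ are $k$-independent.
\end{cor}
\begin{proof}
Apply the theorem with $z_i = a_i z$.
\end{proof}

\begin{lem} \label{corank}
Let $Y$ be a smooth projective variety, and let $F \subset CH^c(Y)$ be a subgroup that contains arbitrarily large finite sets of $0$-independent cycles.  Then the image of $F \otimes \Q/\Z$ in $CH^c(Y) \otimes \Q/\Z$ is isomorphic to $(\Q/\Z)^{\oplus\infty}$, and $CH^c(Y)/\ell$ is infinite for every prime $\ell$.
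\end{lem}
\begin{proof}
Let $z_1, \dotsc, z_r$ be $0$-independent, with constant $N$.  If $\sum z_i \otimes a_i/m = 0$, then $m' \sum a_i z_i$ is divisible by $mm'$ for some $m' > 0$, so $m \mid Na_i$.  Thus the map $(\Q/\Z)^r \to CH^c(Y) \otimes \Q/\Z$ has finite kernel, and the image of $F \otimes \Q/\Z$ is a divisible torsion group of infinite corank at every prime.  It is countable, because algebraically trivial cycles form a divisible subgroup of countable index.  This gives the first claim.  For the second, the $\ell$-torsion in $CH^c(Y) \otimes \Q/\Z$ is $(CH^c(Y)/\text{torsion})/\ell$.
\end{proof}

\section{Products of three elliptic curves} \label{elliptic_sec}

Our first family has only $t - e = 1$, but it carries infinitely many cycles.  Let $B = (\Aff^1 \setminus \{0,1\})^3$, with coordinates $\lambda_1, \lambda_2, \lambda_3$, and let $\X \to B$ have fibers $E_1 \times E_2 \times E_3$, where $E_i$ is the plane cubic
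\[ y_i^2 = f_i(x_i) = x_i(x_i-1)(x_i-\lambda_i). \]

To get a 3-degeneration in degree 3, set $(\lambda_1,\lambda_2,\lambda_3) = (\epsilon, a_2\epsilon, a_3\epsilon)$.  Let $T$ be the set of triples $(\epsilon,a_2,a_3)$ with $a_2 a_3 \ne 0$ and all $\lambda_i \ne 1$, let $D$ be the divisor $\epsilon = 0$, and let $\U$ be the fiber product of the smooth loci of the three families of cubics.  Then $U_0 = \Gm^3$, and we take $\gamma_0 = (S^1)^3$.  It moves to the product of the three vanishing circles.  The monodromy group is Zariski dense in $SL_2^3$, so
\[ P_\Q = H_1(E_1,\Q) \otimes H_1(E_2,\Q) \otimes H_1(E_3,\Q). \]

Let $\rho_i = \Delta - 0 \times E_i - E_i \times 0$ be the usual projector onto $H^1(E_i)$, and let $\rho = \rho_1 \times \rho_2 \times \rho_3$.  Its image in cohomology lies in degree 3, so any cycle in the image of $\rho$ is homologically trivial on the fibers.

\begin{prop} \label{elliptic_prop}
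For every $r$ there is an \'etale map $B_1 \to B$ and cycles $w_1, \dotsc, w_r \in CH^2(\X_{B_1})$ in the image of $\rho$ such that $\nu(w_1), \dotsc, \nu(w_r)$ are linearly independent.
\end{prop}

\noindent The idea of producing many cycles from one by applying isogenies is due to Nori \cite{nori_abelian}, and it was applied to products in \cite{schoen_mod_n, diaz}.  We need a statement about the classes $\nu(w_j)$ rather than the cycles, so we give a direct proof using Inose's pencil on a Kummer surface \cite{inose}.

\begin{proof}
Step 1: The pencil.

Let $C_u$ be the plane cubic with affine equation $f_1(x_1) = u^2 f_2(x_2)$.  Setting $u = y_1/y_2$ gives a rational map of degree 2 from $E_1 \times E_2$ to the total space of the family $\{C_u\}$, which identifies the latter birationally with $(E_1 \times E_2)/\pm1$.  The form $\omega = dx_1 \wedge dx_2/y_1 y_2$ descends to a form $\Theta$ that is holomorphic wherever the total space is smooth.

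For general $\lambda_1$ and $\lambda_2$, the critical points of $f_1$ and $f_2$ are non-degenerate, and the four ratios of a critical value of $f_1$ to a critical value of $f_2$ are distinct.  If $u_0^2$ is one of these ratios, then $C_{u_0}$ has a single node and the total space is smooth along it.  So near $u_0$ we have a Tate uniformization $C_u \cong \C^*/Q^\Z$, with origin at a flex, where $Q$ is a local coordinate centered at $u_0$.  If $\zeta$ is the coordinate on $\C^*$, then
\[ \Theta = g(Q)\, dQ \wedge d\zeta/\zeta \]
for a holomorphic function $g$ that is not identically zero. \medskip

Step 2: The cycles.

For $\lambda_3$ near 0 we similarly have $E_3 \cong \C^*/Q_3^\Z$, where $Q_3$ is a holomorphic function of $\lambda_3$ that vanishes at 0.  For $j = 1, \dotsc, r$, define $u_j$ by the equation $Q = Q_3^j$.  The identity of $\C^*$ induces an isogeny
\[ \psi_j\colon C_{u_j} \to E_3 \]
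of degree $j$.  All of this depends holomorphically on $(\lambda_1,\lambda_2)$ in a small polydisc and $\lambda_3$ in a small punctured disc.

The family $\{C_u\}$ is not isotrivial, so the scheme parametrizing a value of $u$, a flex of the smooth cubic $C_u$, and an isogeny $C_u \to E_3$ of degree $j$ is quasi-finite over a dense open set of $B$.  Take the fiber product of these schemes for $j = 1, \dotsc, r$, and let $B_1$ be the reduced irreducible component containing the holomorphic section that we have just described, shrunk so that it is \'etale over $B$.  Over $B_1$, the curve $y_1 = u_j y_2$ in $E_1 \times E_2$ maps to $C_{u_j}$ and then by $\psi_j$ to $E_3$.  Let $\Gamma_j \subset \X_{B_1}$ be the closure of the graph, and let $w_j = \rho_* \Gamma_j$. \medskip

Step 3: Independence.

Suppose that $\sum a_j \nu(w_j) = 0$.  The Leray classes of the $w_j$ have coefficients in the image of $\rho$, which maps isomorphically to $P_\Q^\vee$, so the Leray class of $\sum a_j w_j$ vanishes.  Fix a general $(\lambda_1,\lambda_2)$ in our polydisc, let $B_0 \subset B_1$ be the component of the curve over it that meets our holomorphic section, and let $\E \to B_0$ be the elliptic surface with fibers $E_3$.  Because $B_0$ is an affine curve, the Leray spectral sequence gives
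\begin{equation} \label{relation}
\sum a_j [w_j] = 0 \quad \text{in } H^4(E_1 \times E_2 \times \E,\Q).
\end{equation}

Regard these classes as correspondences from $E_1 \times E_2$ to $\E$ and apply them to $\omega$.  The correspondence $\Gamma_j$ takes $\omega$ to the class of a holomorphic 2-form $\Theta_j$ on a smooth compactification $\bar\E$, obtained by pulling back and taking the trace.  Over our punctured disc it is
\[ \Theta_j = 2j\, g(Q_3^j)\, d(Q_3^j) \wedge d\zeta/\zeta. \]
The projectors make no difference: $\rho_1 \times \rho_2$ fixes $\omega$, and $\rho_3$ fixes the class of $\Theta_j$ because a holomorphic 2-form vanishes on the fibers and on the zero section.  So \eqref{relation} gives $\sum a_j [\Theta_j] = 0$ in $H^2(\E,\C)$.  The kernel of $H^2(\bar\E,\C) \to H^2(\E,\C)$ is of type $(1,1)$, so $\sum a_j \Theta_j = 0$ as a form.  But the $\Theta_j$ vanish to different orders in $Q_3$, so all the $a_j$ are zero.
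\end{proof}

\section{Hypersurfaces containing a linear space} \label{hypersurface_sec}

Our second family carries only one cycle that we will use, but $t - e$ can be as large as we like.  Fix odd integers $d \ge 3$ and $p \ge 1$ with $dp \ge 5$, and set
\[ n = dp - 2, \qquad e = \frac{n+1}2, \qquad t = (d-1)p - 1. \]
Take coordinates $x_{ij}$ on $\P^{n+1}$, where $1 \le i \le p$ and $1 \le j \le d$.  The linear space $x_{11} = \dotsb = x_{p1} = 0$ has dimension $t \ge e-1$; fix a subspace $\Pi$ of dimension $e-1$ inside it.  Let $B$ be the space of forms of degree $d$ that vanish on $\Pi$ and define a smooth hypersurface, and let $\X \to B$ be the universal family.  If $h$ is the hyperplane class, then the cycle
\[ w = d\,\Pi - h^e \in CH^e(\X) \]
has degree zero on the fibers, so it is homologically trivial on them by the Lefschetz hyperplane theorem.

\begin{prop} \label{hypersurface_prop}
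The family $\X \to B$ has a $t$-degeneration in degree $n$ for which $P_\Q$ is all of $H_n(X_b,\Q)$, and $\nu(w) \ne 0$.
\end{prop}

\noindent We prove this in the next two subsections.

\subsection{The degeneration}

Let
\[ F_0 = \sum_{i=1}^p x_{i1} x_{i2} \dotsm x_{id}, \]
which vanishes on $\Pi$.  Let $o$ be the point where $x_{p1} = 1$ and the other coordinates vanish, which does not lie on $\Pi$.  Consider the forms
\[ F = F_0 - \epsilon^{d(d-1)} G, \]
where $\epsilon \in \Aff^1$, and $G$ is a form of degree $d$ with $G|_\Pi = 0$ and $G(o) = 1$.  A general member of $B$ arises in this way.  From the space of pairs $(\epsilon,G)$, remove the closure of the locus where $\epsilon \ne 0$ and $F$ is singular; call the result $T$, and let $D \subset T$ be the divisor $\epsilon = 0$.

In the chart $x_{p1} = 1$, substitute $x_{ij} = \epsilon^{d-1} y_{ij}$ for $i < p$, and $x_{pj} = \epsilon^d y_{pj}$ for $j \ge 2$.  Then
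\[ F = \epsilon^{d(d-1)} \bigl( f(y) - G_\epsilon(y) \bigr), \]
where $G_0 = 1$ and $f = \mu_1 + \dotsb + \mu_p$ is the sum of the monomials
\[ \mu_i = y_{i1} \dotsm y_{id} \quad (i < p), \qquad \mu_p = y_{p2} \dotsm y_{pd}. \]
Let $\U$ be the open subset of the hypersurface $f = G_\epsilon$ in $T \times \Aff^{n+1}$ where the projection to $T$ is smooth.  Over $D$ its fiber is the smooth affine variety $U_0 = \{ f = 1 \}$.

\begin{lem}
Every class in $H_n(U_0,\Z)$ is divisible by $\tau^t$.
\end{lem}
\begin{proof}
Let $t_i = \deg \mu_i - 1$, so $t_i \ge 1$ and $\sum t_i = t$.  The equation $f=1$ is affine-linear in the variables $y_{1d}, \dotsc, y_{pd}$.  Forgetting them makes $U_0$ an affine bundle over the open set $O \subset \Aff^t$ where at least one of their coefficients is non-zero.  The complement of $O$ is the product of the complements of $\Gm^{t_i} \subset \Aff^{t_i}$, so
\[ M(\Aff^t/O) \cong \bigotimes_i M(\Aff^{t_i}/\Gm^{t_i}). \]
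Writing $\tilde M$ for reduced motives, we get
\[ \tilde M(U_0) \cong \tilde M(O) \cong \Bigl( \bigotimes_i \tilde M(\Gm^{t_i}) \Bigr)[p-1]. \]
This is a sum of Tate motives $\Lambda(a)[a+p-1]$ with $a \le t$.  Since $n = t+p-1$, the homology in degree $n$ comes from the summand $\Lambda(t)[n]$.
\end{proof}

Let $\gamma_0 \subset U_0$ be the set of points such that for each $i$, the monomial $\mu_i$ is real and non-negative and all the variables appearing in it have the same absolute value.  This is the topological join of the tori $(S^1)^{t_i}$, and is a compact orientable $n$-cycle.  Over the interior of the simplex $\{\mu_i \ge 0,\ \sum \mu_i = 1\}$ it is a trivial $(S^1)^t$-bundle.  This completes the data of a $t$-degeneration.

\begin{lem} \label{nonzero_class}
The resulting vanishing class is non-zero in $H_n(X_b,\Q)$.
\end{lem}
\begin{proof}
Let $dy$ be the standard volume form on $\Aff^{n+1}$.  On $U_0$ we have
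\[ \frac{dy}{df} = \pm \bigwedge_{j<d} \frac{dy_{ij}}{y_{ij}} \wedge d\mu_1 \wedge \dotsb \wedge d\mu_{p-1}, \]
so the integral of $dy/df$ over $\gamma_0$ is $I = \pm(2\pi i)^t/(p-1)!$, which is not zero.  The integral over the corresponding cycle in $\{f = v\}$ is $Iv^{p-1}$.  So if $\sigma \subset \Aff^{n+1} \setminus U_0$ is the tube over $\gamma_0$, then for $v$ near 1 we have
\[ \int_\sigma \frac{dy}{f-v} = 2\pi i\, I v^{p-1}. \]
Differentiating $p-1$ times and setting $v=1$, we get
\begin{equation} \label{period}
\int_\sigma \frac{dy}{(f-1)^p} = 2\pi i\, I \ne 0.
\end{equation}

Now let $\Omega$ be the standard generator of $H^0(\omega_{\P^{n+1}}(n+2))$.  Because $dp = n+2$, the form $\Omega/F^p$ is regular on the complement of $X_b = \{F=0\}$.  Our substitution has Jacobian $\epsilon^{d(d-1)p}$, so it takes $\Omega/F^p$ to $\pm dy/(f - G_\epsilon)^p$.  For small $\epsilon \ne 0$, the cycle $\sigma$ represents the tube over the vanishing class, and the integral of $\Omega/F^p$ over it is non-zero by \eqref{period} and continuity.
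\end{proof}

\subsection{The normal function}

The rest of the proof of Proposition \ref{hypersurface_prop} is Griffiths' argument \cite{griffiths}.  For the facts about Lefschetz pencils that we use, see \cite[Ch.~2 and 3]{voisin}.

Let $W \subset \P^{n+2}$ be the Fermat hypersurface of degree $d$, which has dimension $2e$ and contains a linear space $L$ of dimension $e$.  The class $\xi = d[L] - h^e$ in $H^{2e}(W,\Q)$ satisfies $\xi \cdot h^e = 0$ and $\xi \cdot L = d\,L^2 - 1 \ne 0$, so it is not a multiple of $h^e$.  Take a Lefschetz pencil of hyperplane sections of $W$, with total space $\tilde W \to \P^1$.  Over a suitable affine open set $B_0 \subset \P^1$, we can choose coordinates on the hyperplanes in which their intersections with $L$ become $\Pi$.  This gives a map $B_0 \to B$, under which $\X$ pulls back to $\tilde W_{B_0}$ and the class of $w$ pulls back to the restriction of $\xi$.

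Since $H_n(W,\Q) = 0$, the vanishing cycles of the pencil span $H_n(X_b,\Q)$, and the monodromy acts irreducibly on it.  Thus Lemma \ref{nonzero_class} gives $P_\Q = H_n(X_b,\Q) \ne 0$.  The vanishing cycles of the pencil are conjugate up to sign, so they are all non-zero.  It follows that for every member of the pencil, smooth or nodal, $H_{2e}(-,\Q)$ is 1-dimensional and spanned by a linear section.

If $\nu(w)$ were zero then, because $B_0$ is an affine curve, $\xi$ would vanish on $\tilde W_{B_0}$.  So the pullback of $\xi$ to $\tilde W$ would be Poincar\'e dual to a sum of classes in $H_{2e}$ of finitely many fibers.  Pushing forward to $W$, we would find that $\xi$ is a multiple of $h^e$, which it is not. \qed

\section{Cubic hypersurfaces} \label{cubic_sec}

\subsection{Products}

We can already prove the theorem that does not involve cubics.

\begin{again}{tenfold_thm}
There is a product $X$ of three elliptic curves and a smooth hypersurface of degree 9 in $\P^8$ such that the kernel of the Abel--Jacobi map on $CH^6(X)$, tensored with $\Q/\Z$, has image $(\Q/\Z)^{\oplus \infty}$ in $CH^6(X) \otimes \Q/\Z$.
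\end{again}
\begin{proof}
Take $d=9$ and $p=1$ in Proposition \ref{hypersurface_prop}, so $n = t = 7$ and $e = 4$.  Since $2 < t-e$, Corollary \ref{induction_step} applied to the cycle 1 on a point shows that $w$ is 2-independent on the geometric generic fiber.  Regard this fiber as a complex variety $Y$, and apply Corollary \ref{induction_step} again, now with the family of \S\ref{elliptic_sec}, where $t=3$ and $e=2$, and with $k=0$.  For every $r$ we get 0-independent cycles
\[ w_1 \times w, \dotsc, w_r \times w \in CH^6(E_1 \times E_2 \times E_3 \times Y). \]
The variety does not depend on $r$, because replacing $B$ with $B_1$ does not change the geometric generic fiber.  A product of two homologically trivial cycles has trivial Abel--Jacobi invariant \cite[Prop.~9.23]{voisin}, so we conclude by Lemma \ref{corank}.
\end{proof}

With cubics the same argument gives the following.  We call a cycle on a product of hypersurfaces \emph{primitive} in a given factor if its pushforward vanishes when that factor is replaced by the ambient projective space.  Define integers $k_i$ and $p_i$ for $i \ge 2$ by
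\[ k_2 = 2, \qquad k_{i+1} = 4k_i + 4, \qquad p_i = 2k_i + 3. \]

\begin{prop} \label{product_of_cubics}
For every $s \ge 2$ there are smooth plane cubics $E_1$, $E_2$, $E_3$ and smooth cubic hypersurfaces $X_i \subset \P^{3p_i - 1}$, for $2 \le i \le s$, such that
\[ (E_1 \times E_2 \times E_3) \times X_2 \times \dotsb \times X_s \]
carries arbitrarily large sets of 0-independent cycles of codimension $2 + \sum (3k_i+4)$, each of which is an exterior product of $s$ homologically trivial cycles and is primitive in all $s+2$ factors.
\end{prop}
\begin{proof}
The family of \S\ref{hypersurface_sec} with $d=3$ and $p = p_i$ has $e = 3k_i + 4$ and $t - e = k_i + 1$, so $k_i < t-e$ and $e + k_i = k_{i+1}$.  Start with the cycle 1 on a point, and apply Corollary \ref{induction_step} for $i = s, s-1, \dotsc, 2$, each time regarding the result as a complex variety.  At stage $i$ we get a $k_i$-independent cycle on $X_i \times \dotsb \times X_s$, namely the exterior product of the cycles $w$ on the factors.  Call the last one $z$.  It is 2-independent, so by Proposition \ref{elliptic_prop} and Corollary \ref{induction_step}, the cycles $w_1 \times z, \dotsc, w_r \times z$ are 0-independent.

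They are primitive in each $X_i$ because $w$ has degree zero.  For the elliptic curves it is enough to check that $\rho_i$ pushes forward to zero in $\P^2 \times E_i$.  If $H$ is the class of a line, then $H|_{E_i} = 3 \cdot 0$, so the diagonal pushes forward to $H^2 \times E_i + 3H \times 0$, and so does $0 \times E_i + E_i \times 0$.
\end{proof}

\subsection{Joins}

To pass from a product of cubics to a single cubic, we use the inductive structure that Shioda and Katsura \cite{sk} introduced for Fermat varieties.  Let $F$ and $G$ be cubic forms in disjoint sets of $a \ge 2$ and $b \ge 2$ variables, defining smooth hypersurfaces $X_F$ and $X_G$.  Then $F+G$ defines a smooth cubic $X \subset \P^{a+b-1}$, which contains the line joining any point of $X_F$ to any point of $X_G$.  Let $J$ be the resulting correspondence from $X_F \times X_G$ to $X$.  It raises the dimension of a cycle by 1.

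\begin{lem} \label{join_lem}
Let $Y$ be a smooth projective variety, and let $z$ be a cycle on $X_F \times X_G \times Y$ that is primitive in the first two factors.  Then $J_* z$ is primitive in the first factor of $X \times Y$, and $J^* J_* z = -3z$.
\end{lem}
\begin{proof}
We suppress $Y$ from the notation.  The blow-up of $\P^{a+b-1}$ along $\P^{a-1} \sqcup \P^{b-1}$ is a $\P^1$-bundle over $\P^{a-1} \times \P^{b-1}$.  In it, the blow-up $\pi\colon \tilde X \to X$ along $X_F \sqcup X_G$ is given by $\alpha^3 F + \beta^3 G = 0$, where $\alpha$ and $\beta$ are coordinates on the fibers.  Let $\varphi\colon R \to X_F \times X_G$ be the restriction of the $\P^1$-bundle, and let $\iota\colon R \hookrightarrow \tilde X$ be its inclusion as a divisor.  Then $J_* z = \pi_* \tilde z$, where $\tilde z = \iota_* \varphi^* z$.

The pushforward of $\tilde z$ to the whole $\P^1$-bundle is pulled back from the pushforward of $z$ to $\P^{a-1} \times \P^{b-1}$, which is zero.  This proves the first claim.

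The exceptional divisors of $\pi$ are $X_F \times \P^{b-1}$ and $\P^{a-1} \times X_G$, and $R$ meets each of them transversely in $X_F \times X_G$.  So the restrictions of $\tilde z$ to them are the two pushforwards of $z$, which vanish.  By the formula for the Chow groups of a blow-up, this implies that $\tilde z = \pi^* \pi_* \tilde z$.  Thus
\[ J^* J_* z = \varphi_* \iota^* \iota_* \varphi^* z = \varphi_* \bigl( c_1(N_{R/\tilde X}) \cdot \varphi^* z \bigr). \]
On a fiber of $\varphi$, the normal bundle of $R$ in the whole $\P^1$-bundle is trivial and that of $\tilde X$ has degree 3, so $N_{R/\tilde X}$ has degree $-3$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{again}{depth_thm}
For every $s \ge 2$ and all sufficiently large $n$, there is a smooth complex cubic $n$-fold $X$ and an integer $c$ such that the image of $\Fprod^s CH^c(X) \otimes \Q/\Z$ in $CH^c(X) \otimes \Q/\Z$ is isomorphic to $(\Q/\Z)^{\oplus \infty}$.
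\end{again}
\begin{proof}
Take the product of $s+2$ cubics from Proposition \ref{product_of_cubics}, and join the factors together one at a time.  By Lemma \ref{join_lem}, and because $J_*$ commutes with pushforward in the remaining factors, our cycles stay primitive in every factor.  They also stay 0-independent: if $\sum a_j J_* z_j$ is divisible by $m$, then so is $3 \sum a_j z_j$.  In the end we get a smooth cubic of dimension
\[ n_s = 7 + 3(p_2 + \dotsb + p_s), \]
with arbitrarily large 0-independent sets in $\Fprod^s CH^c$, where $c = (n_s + s)/2$.

We can increase the dimension by 2 and $c$ by 1 as often as we like.  To do so, take a smooth cubic in $\P^1$, multiply our cycles by the difference of two of its three points, and join again; the new cycles are primitive, and they are 0-independent because we recover the old ones by restricting to one of the points.  So Lemma \ref{corank} proves the theorem for all $n \ge n_s$ with $n \equiv n_s \pmod 2$.  The $p_i$ are odd, so $n_{s+1}$ has the opposite parity, and since $\Fprod^{s+1} \subset \Fprod^s$ we get all $n \ge n_{s+1}$.
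\end{proof}

Recall that the Kuznetsov component of a cubic $n$-fold is defined by the semi-orthogonal decomposition $D^b(X) = \langle \A_X, \mathcal O_X, \dotsc, \mathcal O_X(n-2) \rangle$.

\begin{again}{cubic_thm}
For every even $n \ge 28$ there is a smooth complex cubic $n$-fold $X$ with the following properties.
\begin{enumerate}
\item[(a)] $CH^{n/2+1}(X) \otimes \Q/\Z \cong (\Q/\Z)^{\oplus \infty}$, and $CH^{n/2+1}(X)/\ell$ is infinite for every prime $\ell$.
\item[(b)] The map $\eta_0\colon K_0(\A_X,\Z/m) \to KU^0(\A_X,\Z/m)$ has infinite kernel for every $m > 1$.
\end{enumerate}
\end{again}
\begin{proof}
(a) Take $s=2$ in the previous proof.  Then $p_2 = 7$, so $n_2 = 28$, and the cycles have codimension $c = n/2+1$.  Apply Lemma \ref{corank} to the whole Chow group. \medskip

(b) The $c^\text{th}$ Newton polynomial in the Chern classes, which is an integral version of $c!\,\mathrm{ch}_c$, is a homomorphism $K_0(X) \to CH^c(X)$ with torsion cokernel.  It becomes surjective after tensoring with $\Q/\Z$, so by (a) the group $K_0(X) \otimes \Q/\Z$ has infinite corank at every prime.  Thus $K_0(X)/m$ is infinite for every $m > 1$, even after dividing out the torsion in $K_0(X)$.  We have $K_0(X) = K_0(\A_X) \oplus \Z^{n-1}$, so $K_0(\A_X,\Z/m) = K_0(\A_X)/m$ is infinite too, whereas $KU^0(\A_X,\Z/m)$ is finite.
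\end{proof}

The cubic 28-fold that we have constructed has an equation of the form
\[ F_1(x_1,x_2,x_3) + F_2(x_4,x_5,x_6) + F_3(x_7,x_8,x_9) + G(x_{10}, \dotsc, x_{30}) = 0, \]
where the $F_i$ are very general and $G$ is very general among cubic forms vanishing on a $\P^9$.  We do not expect 28 to be optimal.  By \cite{ae} the conclusion of Theorem \ref{cubic_thm} fails for every cubic 4-fold, and we do not know what happens for even $n$ from 6 to 26.

\end{document}
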